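\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper, total={15cm, 23cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RN}{\mathbb R^n}
\newcommand{\BMO}{\operatorname{BMO}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}

\begin{document}

\title[$\BMO$ and $A_\infty$ on balls in high dimensions]{Sharp dependence on the dimension in the John-Nirenberg and reverse H\"older inequalities on balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

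\begin{abstract}
We prove that the best constant in the John-Nirenberg inequality on the Euclidean balls of $\RN$ is of order $\log n/\log\log n$. In particular, it is not dimension-free. Up to heights of order $\log n$, a $\BMO$ function need satisfy nothing better than Chebyshev's inequality. Above them, its distribution function decays exponentially at a rate independent of $n$. We also show that the optimal gain in the reverse H\"older inequality for $A_\infty$ weights is of order $1/\log n$, and we deduce the sharp dimensional constants in the embeddings of $\BMO$ into weighted $\BMO$ spaces. For the balls of an arbitrary norm the John-Nirenberg constant is $O(n)$, and for polydiscs it grows at least like a power of $n$.
\end{abstract}

\maketitle

\section{Introduction and main results}

Given a Euclidean ball $B\subset\RN$, let $\mu_B$ be the normalized Lebesgue measure on $B$ and let $f_B=\int f\,d\mu_B$. For a real locally integrable function $f$, a weight $v$ and a positive functional $Y$ on the family of balls, we set
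\[
\|f\|_{\BMO}=\sup_B\int|f-f_B|\,d\mu_B,\qquad
\|f\|_{\BMO_{v,Y}}=\sup_B\frac1{Y(B)}\int_B|f-f_B|\,v .
\]
Muckenhoupt and Wheeden \cite{MW} proved that the two spaces coincide when $v\in A_\infty$ and $Y(B)=v(B)$. Hyt\"onen and P\'erez \cite{HP} bounded the norm of the embedding by the Fujii-Wilson constant of $v$. Ombrosi, P\'erez, Rela and Rivera-R\'{\i}os \cite{OPRR} then showed that, for arbitrary $v$ and $Y$, this norm is comparable to a generalized Fujii-Wilson constant. These papers use cubes, a choice that does not affect $\BMO$ or $A_\infty$ but does affect the constants.

The theory rests on two self-improvement properties. One is the John-Nirenberg inequality \cite{JN},
\begin{equation}\label{JN}
\|f-f_B\|_{\exp L(B)}\le J_n\|f\|_{\BMO},
\end{equation}
where $\|g\|_{\exp L(B)}=\inf\{a>0:\int e^{|g|/a}d\mu_B\le2\}$ and $J_n$ denotes the best constant. The other is the reverse H\"older inequality for $w\in A_\infty$ \cite{CF},
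\begin{equation}\label{RHI}
\Big(\int w^{1+\varepsilon}\,d\mu_B\Big)^{\frac1{1+\varepsilon}}\le2\,w_B .
\end{equation}

The role of the weight in these estimates is well understood, but the role of the dimension is much less so. The Calder\'on-Zygmund decomposition produces constants that are exponential in $n$, such as the factor $\tau_n\approx2^n$ in the exponent $\varepsilon=1/(\tau_n[w]_{A_\infty})$ of \cite{HP,OPRR}; see also \cite{CR}. For rectangles both inequalities are dimension-free \cite{Kor,LPR}. For cubes, Wik \cite{Wik} reduced the John-Nirenberg constant to $O(\sqrt n)$, and Cwikel, Sagher and Shvartsman \cite{CSS} studied the question of whether it is bounded; see also \cite{BDG}. For balls we know of no earlier upper bound better than a power of $n$, and of no lower bound tending to infinity. In view of the dimension-free estimates for maximal functions \cite{SS,Bou}, one might expect $J_n$ to be bounded.

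Our first result shows that it is not, and gives its exact order. Throughout, $n\ge3$, the letters $c,C$ denote positive absolute constants, and $\approx$ means comparability up to absolute constants. Let
\[
\Theta_n(t)=\sup\big\{\mu_B(\{|f-f_B|>t\}):\ B\subset\RN\text{ a ball},\ \|f\|_{\BMO}\le1\big\}.
\]

\begin{theorem}\label{ThmJN}
We have
\[
J_n\approx\frac{\log n}{\log\log n}.
\]
Moreover, there are absolute constants $c,C$ such that
\begin{enumerate}
\item $c/t\le\Theta_n(t)\le1/t$ for $1\le t\le c\log n$;
\item $\Theta_n(t)\le e^{-ct}$ for $t\ge C\log n$, while $\Theta_n(t)\ge e^{-Ct}$ for all $t\ge1$.
\end{enumerate}
\end{theorem}

Thus there is no self-improvement below heights of order $\log n$, and above them the dimension plays no role. The same threshold governs weights. We measure the $A_\infty$ condition by Hru\v{s}\v{c}ev's constant \cite{Hru}, and we also use the $A_2$ constant:
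\[
[w]_{\exp}=\sup_B w_B\,e^{-(\log w)_B},\qquad [w]_{A_2}=\sup_Bw_B\,(w^{-1})_B .
\]
By Jensen's inequality, $[w]_{\exp}$ is at most any of the $A_p$ constants of $w$.

\begin{theorem}\label{ThmRHI}
\begin{enumerate}
\item For each $H\ge1$ there are $\delta,N,c_H>0$, depending only on $H$, with the following property. If $[w]_{\exp}\le H$, then for every ball $B\subset\RN$
\begin{equation}\label{polyRHI}
\int w^{1+\delta}\,d\mu_B\le n^N\,w_B^{1+\delta},
\end{equation}
and \eqref{RHI} holds with $\varepsilon=c_H/\log n$.
\item There are absolute constants $H_0,C$ such that, for all large $n$, some weight on $\RN$ with $[w]_{A_2}\le H_0$ fails \eqref{RHI} with $\varepsilon=C/\log n$.
\end{enumerate}
\end{theorem}

The positive parts of both theorems come from a comparison with Gaussian averages in which no dimensional constant is lost.

\begin{definition}
Let $\gamma_{x,s}$ be the Gaussian measure on $\RN$ with mean $x$ and covariance $sI$, and write $\gamma(f)=\int f\,d\gamma$. Taking suprema over all $\gamma=\gamma_{x,s}$, we define
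\[
\|f\|_{\G}=\sup_\gamma\int|f-\gamma(f)|\,d\gamma,\qquad
[w]_{\G}=\sup_\gamma\gamma(w)\,e^{-\gamma(\log w)} .
\]
\end{definition}

\begin{theorem}\label{ThmGauss}
We have $\|f\|_{\G}\le C\|f\|_{\BMO}$. If $[w]_{\exp}\le H$, then $[w]_{\G}\le H'$, where $H'$ depends only on $H$.
\end{theorem}

Quantities of this kind are familiar from \cite{PV,JM}, and their comparability with the classical ones for fixed $n$ is standard. Their self-improvement follows from the theory of continuous martingales \cite{Kaz}. What is new in Theorem \ref{ThmGauss} is the uniformity in $n$.

The logarithm has a geometric explanation. Most of the volume of the unit ball lies in a layer of thickness $1/n$. A Gaussian of the same size, or a comparable ball centered well away from the origin, spreads over a layer of thickness $1/\sqrt n$. Passing from a Gaussian to a ball therefore costs a factor $\sqrt n$ in measure, that is, $\log n$ in height. Conversely, a function of height $\log n$ can be placed on a small part of the thin layer without being noticed by balls of intermediate size.

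Our last result shows that logarithmic growth is not a general feature of normed spaces. For a symmetric convex body $K\subset\RN$, let $J(K)$ be the best constant in \eqref{JN} when balls are replaced, on both sides, by the sets $x+rK$.

\begin{theorem}\label{ThmNorms}
Every symmetric convex body $K\subset\RN$ satisfies $J(K)\le Cn$. If $n=2d$ and $K$ is the unit polydisc of $\mathbb C^d$, then
\[
J(K)\ge c\,\frac{n^{1/3}}{\log n}.
\]
\end{theorem}

\begin{remark}
We do not know the largest possible order of $J(K)$, and we have not optimized the dependence on $H$ in Theorem \ref{ThmRHI}. The upper bounds use balls that are not contained in $B$, so they concern functions and weights defined on all of $\RN$.
\end{remark}

Section \ref{Sec:Cor} contains consequences of Theorems \ref{ThmJN} and \ref{ThmRHI}. These two theorems and Theorem \ref{ThmGauss} are proved in Section \ref{Sec:Proofs}, and Theorem \ref{ThmNorms} is proved in Section \ref{Sec:Norms}.

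\section{Some applications and consequences of the main results}\label{Sec:Cor}

Let $B_0$ be the unit ball. For $1\le\lambda\le\frac1{16}\log n$, we construct in Section \ref{sec:lower} a function $f_\lambda$ such that
\begin{equation}\label{example}
0\le f_\lambda\le\lambda,\quad \|f_\lambda\|_{\BMO}\le C_0,\quad (f_\lambda)_{B_0}\le8,\quad \mu_{B_0}(\{f_\lambda=\lambda\})\ge\frac c\lambda,
\end{equation}
where $C_0\ge1$ is absolute. These functions show that the estimates of this section are sharp.

\subsection{The $L^p$ oscillations}

\begin{corollary}\label{CorLp}
For $1\le p<\infty$,
\[
\sup_{\|f\|_{\BMO}\le1}\ \sup_B\Big(\int|f-f_B|^p\,d\mu_B\Big)^{1/p}\approx p+(\log n)^{1-\frac1p}.
\]
\end{corollary}

In particular, the $L^1$ and $L^2$ definitions of $\BMO$ are equivalent with a best constant of order $\sqrt{\log n}$.

\begin{proof}
Suppose that $g\ge0$ satisfies $\nu(\{g>t\})\le e^{-bt}$ for $t\ge T$, where $\nu$ is a probability measure. Then $\int(g-T)_+^p\,d\nu\le\Gamma(p+1)b^{-p}$, and so
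\begin{equation}\label{tailLp}
\|g\|_{L^p(\nu)}\le\|\min\{g,T\}\|_{L^p(\nu)}+Cp/b .
\end{equation}
By Theorem \ref{ThmJN}, this applies to $g=|f-f_B|$ and $\nu=\mu_B$ with $b=c$ and $T=C\log n$. The first term on the right is at most $T^{1-1/p}$, since $\int g\,d\mu_B\le1$.

Conversely, the supremum is at least $t\,\Theta_n(t)^{1/p}$ for every $t$. Take $t=p$ and, when $n$ is large, $t=c\log n$.
\end{proof}

\subsection{Generalized Fujii-Wilson conditions}

By Stein's theorem \cite{St}, the Fujii-Wilson integral $\int_BM(v\chi_B)$ is comparable, with dimensional constants, to $\int_Bv\log(e+v/v_B)$. We use the second expression, which involves no maximal operator, and set
\[
[v]_Y=\sup_B\frac1{Y(B)}\int_Bv\log\Big(e+\frac v{v_B}\Big).
\]
With this normalization we can identify the dimensional constant in the embedding theorem of \cite{OPRR}.

\begin{corollary}
For every weight $v$ and every functional $Y$,
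\[
\|f\|_{\BMO_{v,Y}}\le C\,\frac{\log n}{\log\log n}\,[v]_Y\,\|f\|_{\BMO}.
\]
The order of the constant cannot be improved, even when $Y(B)=v(B)$.
\end{corollary}

\begin{proof}
Let $\|f\|_{\BMO}=1$. Apply $ab\le e^a-1+b\log(e+b)$ with $a=|f-f_B|/J_n$ and $b=v/v_B$, and integrate. This gives
\[
\int_B|f-f_B|\,v\le2J_n\int_Bv\log\Big(e+\frac v{v_B}\Big).
\]

For the sharpness, let $n$ be so large that $\lambda=\frac1{16}\log n\ge16$. Put $f=f_\lambda$, $v=1+f/\log\lambda$ and $Y(B)=v(B)$. On the part of a ball $B$ where $v>2v_B$ we have
\[
\frac v{v_B}\le\frac{2|f-f_B|}{\log\lambda},\qquad \log\Big(e+\frac v{v_B}\Big)\le2\log\lambda .
\]
Hence $[v]_Y\le\log(e+2)+4C_0$. On the other hand, \eqref{example} gives $v_{B_0}\le9$ and $\int|f-f_{B_0}|\,v\,d\mu_{B_0}\ge c\lambda/\log\lambda$.
\end{proof}

\subsection{The $A_\infty$ class}

\begin{corollary}
If $[w]_{\exp}\le H$ and $1\le p<\infty$, then for every ball $B$
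\[
\Big(\frac1{w(B)}\int_B|f-f_B|^p\,w\Big)^{1/p}\le C_H\,(p+\log n)\,\|f\|_{\BMO},
\]
where $C_H$ depends only on $H$. The factor $p+\log n$ has the optimal order, already among weights with $[w]_{A_2}\le2$.
\end{corollary}

\begin{proof}
We may assume that $\delta\le1$ in \eqref{polyRHI} and that $\|f\|_{\BMO}=1$. H\"older's inequality gives $w(E)/w(B)\le n^N\mu_B(E)^{\delta/2}$ for $E\subset B$. By Theorem \ref{ThmJN}, we may then apply \eqref{tailLp} to $d\nu=w\chi_B\,dx/w(B)$, with $b$ and $T/\log n$ depending only on $H$.

The term $p$ is needed for $w=1$, by Corollary \ref{CorLp}. For the term $\log n$, take $\lambda=\frac1{16}\log n\ge16$, $f=f_\lambda$ and $w=1+f/C_0$. Since $w\ge1$, we have $w_B/w\le1+|w-w_B|$, and so $[w]_{A_2}\le2$. By \eqref{example}, $w_{B_0}\le9$ and $\int|f-f_{B_0}|\,w\,d\mu_{B_0}\ge c\lambda$.
\end{proof}

\section{Proofs of the main results}\label{Sec:Proofs}

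We write $\xi,\xi'$ for independent random points uniformly distributed in $B_0$, and $\omega_n=|B_0|$. The coordinate $\xi_1$ has variance $1/(n+2)$ and density
\begin{equation}\label{marginal}
\frac{\omega_{n-1}}{\omega_n}(1-u^2)^{\frac{n-1}2}\quad(|u|<1),\qquad\text{where}\quad c\sqrt n\le\frac{\omega_{n-1}}{\omega_n}\le\sqrt n .
\end{equation}

\subsection{Proof of Theorem \ref{ThmGauss}}

A Gaussian is a mixture of concentric balls, but the averages of $f$ over these balls may vary too quickly with the radius. We use instead a mixture of convolutions of two balls. Changing one of the two radii then amounts to translating the other ball, and this is much cheaper.

Let $A_rf(y)=f_{B(y,r)}$. Fix $x\in\RN$ and put
\[
U(a,b)=\E f(x+a\xi+b\xi')=\E A_bf(x+a\xi)=U(b,a).
\]

\begin{lemma}\label{LemTwo}
If $\|f\|_{\BMO}\le1$, then for all $a,b,\rho>0$
\begin{gather}
\E\,|f(x+a\xi+b\xi')-U(a,b)|\le2,\label{two1}\\
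|U(a,b)-U(\rho,\rho)|\le C\Big(1+\sqrt n\,\Big|\log\frac a\rho\Big|+\sqrt n\,\Big|\log\frac b\rho\Big|\Big).\label{two2}
\end{gather}
\end{lemma}

\begin{proof}
Let $X=x+a\xi+b\xi'$. Conditioning on $\xi$ gives $\E|f(X)-A_bf(x+a\xi)|\le1$. Also
\begin{equation}\label{identity}
A_bf(x+a\xi)-U(a,b)=\E_{\xi'}\big[f(X)-A_af(x+b\xi')\big].
\end{equation}
Conditioning on $\xi'$ shows that this has $L^1$ norm at most $1$. This proves \eqref{two1}.

Let $B=B(y,r)$ and $B'=B(y',r)$. Each line parallel to $y-y'$ meets $B\setminus B'$ in length at most $|y-y'|$, so $|B\setminus B'|\le|y-y'|\,\omega_{n-1}r^{n-1}$. If $|y-y'|\le r/(2\sqrt n)$, it follows that $|B\cap B'|\ge|B|/2$. Averaging $|f-f_B|+|f-f_{B'}|$ over $B\cap B'$ then gives $|f_B-f_{B'}|\le4$. Subdividing the segment from $y$ to $y'$, we obtain in general
\[
|A_rf(y)-A_rf(y')|\le4\Big(1+2\sqrt n\,\frac{|y-y'|}r\Big).
\]
Since $|\xi|\le1$, this implies
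\begin{equation}\label{oneradius}
|U(a,b)-U(a',b)|\le4\Big(1+2\sqrt n\,\frac{|a-a'|}b\Big).
\end{equation}

By symmetry we may assume that $a\le b$. Then \eqref{oneradius} gives
\[
|U(a,b)-U(b,b)|\le4+8\sqrt n\log(b/a).
\]
If $r\le r'\le e^{1/\sqrt n}r$, then $r'-r\le2r/\sqrt n$. Using \eqref{oneradius} once in each variable, we get $|U(r,r)-U(r',r')|\le40$. Therefore
\[
|U(b,b)-U(\rho,\rho)|\le40\big(1+\sqrt n\,|\log(b/\rho)|\big),
\]
and \eqref{two2} follows.
\end{proof}

Let $R,R'$ have density proportional to $r^{n+1}e^{-r^2/2}$ on $(0,\infty)$, with $R,R',\xi,\xi'$ independent. The density of $R\xi$ at $y$ is proportional to $\int_{|y|}^\infty re^{-r^2/2}dr=e^{-|y|^2/2}$, so $R\xi$ is a standard Gaussian vector. Hence $\gamma=\gamma_{x,s}$ is the law of
\[
X=x+a\xi+b\xi',\qquad a=\sqrt{s/2}\,R,\quad b=\sqrt{s/2}\,R'.
\]
Put $\rho=\sqrt{s(n+2)/2}$ and $\eta=\sqrt n\,|\log(a/\rho)|$.

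Let $k=(n+2)/2$. For $|h|\le k/2$, Stirling's formula gives
\[
\E\,(a/\rho)^{2h}=\frac{\Gamma(k+h)}{k^h\,\Gamma(k)}\le C\Big(1+\frac hk\Big)^{k+h}e^{-h}\le Ce^{h^2/k}.
\]
Taking $2h=\pm\theta\sqrt n$, we obtain
\begin{equation}\label{moment}
\E e^{\theta\eta}\le Ce^{\theta^2/2},\qquad0\le\theta\le\sqrt n/2 .
\end{equation}
In particular $\E\eta\le C$. Applying Lemma \ref{LemTwo} conditionally on $a$ and $b$, we conclude that
\begin{equation}\label{gaussosc}
\int|f-U(\rho,\rho)|\,d\gamma\le C\|f\|_{\BMO}.
\end{equation}
This proves the first assertion.

Now let $[w]_{\exp}\le H$, $f=\log w$ and $L=2\log(1+H)$. By Jensen's inequality,
\begin{equation}\label{logw}
\int|f-f_B|\,d\mu_B=2\int(f-f_B)_+\,d\mu_B\le2\log\int(1+e^{f-f_B})\,d\mu_B\le L .
\end{equation}
For fixed $a,b$, identity \eqref{identity} and Jensen's inequality give
\[
\E_\xi\, e^{A_bf(x+a\xi)-U(a,b)}\le\E_{\xi'}\big[A_aw(x+b\xi')\,e^{-A_af(x+b\xi')}\big]\le H .
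\]
Since $A_bw\le He^{A_bf}$, it follows that $\E_{\xi,\xi'}w(X)\le H^2e^{U(a,b)}$. We average in $a$ and $b$, and use \eqref{two2} and \eqref{gaussosc}. For an absolute constant $C_1$,
\[
\gamma(w)\le H^2e^{\gamma(f)+C_1L}\big(\E e^{C_1L\eta}\big)^2 .
\]
If $C_1L\le\sqrt n/2$, then \eqref{moment} finishes the proof.

Otherwise $n$ is bounded in terms of $H$, and dimensional constants are allowed. Let $B=B(x,\sqrt s)$. The standard estimate $|f_{rB}-f_B|\le C_nL(1+|\log r|)$ gives
\[
w_{rB}\le He^{f_B}(er)^{C_nL}\quad(r\ge1),\qquad w_{rB}\le r^{-n}w_B\le He^{f_B}r^{-n}\quad(r\le1).
\]
The variable $R$ has finite moments of every order $\ge-n$. Hence $\gamma(w)=\E w_{RB}\le C(n,H)e^{f_B}$ and $\gamma(f)=\E f_{RB}\ge f_B-C(n,H)$, which completes the proof. \qed

\subsection{Proof of the upper bounds in Theorems \ref{ThmJN} and \ref{ThmRHI}}

The next lemma is classical in the language of martingales \cite{Kaz}, and its second part follows the argument of \cite{CF}. We include the proof to show that $n$ does not enter.

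\begin{lemma}\label{LemMart}
Let $\gamma=\gamma_{x,s}$.
\begin{enumerate}
\item If $\|f\|_{\G}\le A$, then $\gamma(\{|f-\gamma(f)|>t\})\le2^{1-t/(2A)}$ for all $t>0$.
\item If $[w]_{\G}\le H'$ and $\|\log w\|_{\G}\le A$, then $\gamma(w^{1+\delta})\le2\gamma(w)^{1+\delta}$ for some $\delta=\delta(A,H')>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be a Brownian motion started at $x$, with filtration $(\F_u)$. The martingale $M_u=\E[f(W_s)\,|\,\F_u]$ is continuous on $[0,s]$, and it equals $\gamma_{W_u,s-u}(f)$ for $u<s$. If $\tau$ is a stopping time, then on $\{\tau<s\}$ the conditional law of $W_s$ given $\F_\tau$ is $\gamma_{W_\tau,s-\tau}$.

(1) Let $\tau_0=0$. Let $\tau_{k+1}$ be the first time after $\tau_k$ at which $|M_u-M_{\tau_k}|=2A$, or $s$ if there is none. On $\{\tau_k<s\}$,
\[
2A\,\PP(\tau_{k+1}<s\,|\,\F_{\tau_k})\le\E\big[|M_s-M_{\tau_k}|\,\big|\,\F_{\tau_k}\big]\le A .
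\]
Hence $\PP(|M_s-M_0|>2Ak)\le\PP(\tau_k<s)\le2^{-k}$.

(2) Let $\beta=e^{-2A}/H'\le1$. By Chebyshev's inequality for $\log w$, each of our Gaussian measures $\gamma'$ satisfies $\gamma'(\{w\ge\beta\gamma'(w)\})\ge1/2$. Normalize $\gamma(w)=1$, put $Z=w(W_s)$, and let $M$ be the martingale associated with $w$. For $t>1$, let $\tau$ be the first time at which $M_u=t$, or $s$ if there is none. Then
\[
\E[Z;\,Z>t]\le\E[Z;\,\tau<s]=t\,\PP(\tau<s)\le2t\,\PP(Z\ge\beta t).
\]
Multiply by $\delta t^{\delta-1}$, where $\delta\le1$, and integrate over $(1,T)$. The finite quantity $I_T=\E[Z\min\{Z,T\}^\delta]$ satisfies
\[
I_T-1\le2\delta\,\E\min\{Z/\beta,T\}^{1+\delta}\le2\delta\beta^{-2}I_T .
\]
For $\delta=\beta^2/4$ this gives $I_T\le2$, and we let $T\to\infty$.
\end{proof}

We also need an elementary lemma, which accounts for the factor $\log\log n$.

\begin{lemma}\label{LemExp}
Let $T\ge3^8$ and $g\ge0$. Suppose that $\int g\,d\mu_B\le1$ and that $\mu_B(\{g>t\})\le T^{-t/(4T)}$ for $t\ge T$. Then $\|g\|_{\exp L(B)}\le8T/\log T$.
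\end{lemma}

\begin{proof}
Let $a=8T/\log T$. Then $e^{T/a}=T^{1/8}$, and the hypothesis on the tail reads $\mu_B(\{g>t\})\le e^{-2t/a}$. By convexity, $e^{g/a}-1\le T^{-7/8}g$ on $\{g\le T\}$. Also
\[
\int_{\{g>T\}}e^{g/a}\,d\mu_B\le e^{-T/a}+\frac1a\int_T^\infty e^{-t/a}\,dt=2T^{-1/8}.
\]
Thus $\int(e^{g/a}-1)\,d\mu_B\le3T^{-1/8}\le1$.
\end{proof}

Let $B=B(x,r)$ and $\gamma=\gamma_{x,r^2/n}$. On $B$ the density of $\gamma$ is at least $(n/2\pi e)^{n/2}r^{-n}$. By Stirling's formula, as in \cite{SS},
\begin{equation}\label{domination}
\mu_B\le C\sqrt n\,\gamma .
\end{equation}
If $\|f\|_{\BMO}\le1$, then Theorem \ref{ThmGauss} and Lemma \ref{LemMart} give
\begin{equation}\label{balltail}
\mu_B(\{|f-\gamma(f)|>t\})\le\min\{1,C\sqrt n\,e^{-ct}\}.
\end{equation}
Integrating in $t$, we find that
\begin{equation}\label{means}
|f_B-\gamma(f)|\le C\log n .
\end{equation}
After changing the constants, \eqref{balltail} and \eqref{means} give $\Theta_n(t)\le e^{-ct}$ for $t\ge C\log n$. The bound $\Theta_n(t)\le1/t$ is Chebyshev's inequality. Lemma \ref{LemExp}, with $T$ a large absolute multiple of $\log n$, yields $J_n\le C\log n/\log\log n$.

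Now let $[w]_{\exp}\le H$. By \eqref{logw} and Theorem \ref{ThmGauss}, part (2) of Lemma \ref{LemMart} applies with $\delta$ depending only on $H$. By \eqref{means},
\[
\gamma(w)\le H'e^{\gamma(\log w)}\le H'n^{CL}e^{(\log w)_B}\le H'n^{CL}w_B .
\]
Together with \eqref{domination}, this gives
\[
\int w^{1+\delta}d\mu_B\le C\sqrt n\,\gamma(w)^{1+\delta}\le n^Nw_B^{1+\delta}
\]
for some $N=N(H)\ge1$, which is \eqref{polyRHI}. Finally, let $\theta=\log2/(N\log n)\le1$. Jensen's inequality for the probability measure $(w/w_B)\,d\mu_B$ gives
\[
\int(w/w_B)^{1+\theta\delta}\,d\mu_B\le n^{\theta N}=2 .
\]
Hence \eqref{RHI} holds with $\varepsilon=\theta\delta$. \qed

\subsection{Proof of the lower bounds in Theorems \ref{ThmJN} and \ref{ThmRHI}}\label{sec:lower}

We use the following inequality of Carbery and Wright \cite[Theorem 8]{CW}. If $P\not\equiv0$ is a polynomial of degree at most two on $\RN$, $B$ is a ball and $\sigma=\|P\|_{L^2(\mu_B)}$, then
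\[
\mu_B(\{|P|\le\epsilon\sigma\})\le C\epsilon^{1/2}\qquad(\epsilon>0),
\]
with $C$ absolute. It follows that $(\sigma/|P|)^{1/4}$ has bounded average, and so does $(|P|/\sigma)^{1/4}$ by H\"older's inequality. Therefore
\begin{equation}\label{poly}
\int\exp\Big(\tfrac14\big|\log|P|-\log\sigma\big|\Big)\,d\mu_B\le C .
\end{equation}

Our examples are products of a logarithmic bump around the unit sphere and the cutoff of a thin slab. As in the theory of pointwise multipliers of $\BMO$ \cite{Steg}, the point is that the cutoff must oscillate very little on every ball where the bump has a large average.

\begin{lemma}\label{LemExample}
Let $n\ge2^{16}$, $1\le\Lambda\le n^{1/16}$, $0<\lambda\le\frac14\log n$ and $\kappa=\Lambda^{-3}n^{-1/2}$. Define
\[
\varphi(y)=\min\big\{1,(2-\Lambda\sqrt n\,|y_1|)_+\big\},\qquad
g(y)=\min\Big\{\lambda,\ \log^+\frac{\kappa}{\big|1-|y|^2\big|}\Big\}.
\]
Then $\varphi=1$ and $g=\lambda$ on a set $E\subset B_0$ with $\mu_{B_0}(E)\ge c/\Lambda$. For every ball $B=B(x,r)$ there is a number $g_0\in[0,\lambda]$ such that
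\begin{equation}\label{gosc}
\int e^{|g-g_0|/4}\,d\mu_B\le C,
\end{equation}
and the following hold:
\begin{enumerate}
\item[(a)] if $r\ge1/2$, then $\varphi_B\le8/\Lambda$;
\item[(b)] if $\Lambda^{-3}\le r<1/2$, then $g_0\le\log2$;
\item[(c)] if $r<\Lambda^{-3}$, then $\int|\varphi-\varphi(x)|\,d\mu_B\le\Lambda^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P(y)=1-|y|^2$ and
\[
E=\{y\in B_0:\ |y_1|\le1/(\Lambda\sqrt n),\ P(y)\le2/n\}.
\]
On $E$ we have $\varphi=1$ and $\kappa/P\ge\frac12n^{5/16}\ge n^{1/4}$, so $g=\lambda$. By \eqref{marginal}, the event $|\xi_1|\le1/(\Lambda\sqrt n)$ has probability at least $c/\Lambda$. Given $\xi_1$, we can write $P(\xi)=(1-\xi_1^2)(1-|\zeta|^2)$ with $\zeta$ uniform in the unit ball of $\mathbb R^{n-1}$. So $P(\xi)\le2/n$ with conditional probability at least $1-(1-2/n)^{(n-1)/2}\ge1/3$. This gives $\mu_{B_0}(E)\ge c/\Lambda$.

Given $B$, let $\sigma=\|P\|_{L^2(\mu_B)}$ and $g_0=\min\{\lambda,\log^+(\kappa/\sigma)\}$. Since $g$ is a $1$-Lipschitz function of $\log|P|$, \eqref{gosc} follows from \eqref{poly}.

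(a) By \eqref{marginal}, the density of $x_1+r\xi_1$ is at most $2\sqrt n$. The function $\varphi$ vanishes unless $y_1$ lies in an interval of length $4/(\Lambda\sqrt n)$.

(b) It suffices to show that $\sigma\ge\kappa/2$. If $|x|\le1/2$, then $\sigma\ge P_B\ge1-|x|^2-r^2\ge1/2$. If $|x|>1/2$, we take $L^2$ norms in the identity $P(x-r\xi)-P(x+r\xi)=4r\,x\cdot\xi$. This gives
\[
\sigma\ge\frac{2r|x|}{\sqrt{n+2}}\ge\frac r{2\sqrt n}\ge\frac\kappa2 .
\]

(c) The integral is at most $\Lambda\sqrt n\,r\,\E|\xi_1|\le\Lambda r$.
\end{proof}

\subsubsection{The functions}

Let $1\le\lambda\le\frac1{16}\log n$. Apply the lemma with $\Lambda=\lambda$ and put $f_\lambda=\varphi g$. In case (a), $(f_\lambda)_B\le8$. In case (b), $(f_\lambda)_B\le g_B\le C$. In case (c),
\[
\int|f_\lambda-\varphi(x)g_0|\,d\mu_B\le\lambda\int|\varphi-\varphi(x)|\,d\mu_B+\int|g-g_0|\,d\mu_B\le C .
\]
Thus $f_\lambda$ has bounded mean oscillation on every ball, and \eqref{example} is proved.

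For $1\le t\le c\log n$, take $\lambda=2(C_0+8)t$. The function $f_\lambda/C_0$ shows that $\Theta_n(t)\ge c/t$. Inequality \eqref{JN} implies $\Theta_n(t)\le2e^{-t/J_n}$, and the choice $t=c\log n$ gives $J_n\ge c\log n/\log\log n$ for large $n$. For the remaining $n$ it is enough to note that $J_n\ge1$.

Next let $f(y)=\log|y_1|$. By \eqref{poly}, $\|f\|_{\BMO}\le C$ and $f_{B_0}\ge-\frac12\log n-C$. For $0<\epsilon\le1$, the set $\{|y_1|<\epsilon/\sqrt n\}$ has $\mu_{B_0}$-measure at least $c\epsilon$, and on it $f_{B_0}-f>\log(1/\epsilon)-C$. Hence $\Theta_n(t)\ge e^{-Ct}$ for $t\ge1$. This completes the proof of Theorem \ref{ThmJN}. \qed

\subsubsection{The weights}

Apply the lemma with $\Lambda=n^{1/16}$ and $\lambda=\frac14\log n$, so that $e^{\lambda/4}=\Lambda$. Put
\[
w=1+\varphi\,e^{g/4}.
\]
In case (a) we have $w_B\le9$, and in case (b) we have $w_B\le C$. In both cases $(w^{-1})_B\le1$.

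In case (c), let $\widetilde w=1+\varphi(x)e^{g/4}$ and $m=1+\varphi(x)e^{g_0/4}$, so that $1\le m\le2\Lambda$. Both $\widetilde w/m$ and $m/\widetilde w$ are at most $e^{|g-g_0|/4}$. By \eqref{gosc}, $\widetilde w_B\le Cm$ and $(\widetilde w^{-1})_B\le C/m$. Moreover,
\[
\int|w^{-1}-\widetilde w^{-1}|\,d\mu_B\le\int|w-\widetilde w|\,d\mu_B\le\frac1\Lambda\le\frac2m .
\]
Hence $w_B\le Cm$ and $(w^{-1})_B\le C/m$. We have shown that $[w]_{A_2}\le H_0$ for an absolute constant $H_0$.

On the other hand, $w_{B_0}\le9$ and $w\ge\Lambda$ on $E$, so
\[
\int w^{1+\varepsilon}\,d\mu_{B_0}\ge c\,n^{\varepsilon/16}.
\]
If \eqref{RHI} holds with $\varepsilon\le1$, then $c\,n^{\varepsilon/16}\le18^2$, and $\varepsilon\log n$ is bounded by an absolute constant. This completes the proof of Theorem \ref{ThmRHI}. \qed

\section{Proof of Theorem \ref{ThmNorms}}\label{Sec:Norms}

In this section a ball means a set $x+rK$, and $\BMO$ is defined with these sets.

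\subsection{The upper bound}

We replace Brownian motion by a discrete martingale whose scales decrease by a factor of about $n$, a device that goes back to \cite{SS}. Let $\|f\|_{\BMO}\le1$. It suffices to consider $B=K$.

If $B'\subset B''$ are balls whose radii have ratio at most $1+1/n$, then $|f_{B'}-f_{B''}|\le e$. Any two balls $B'\subset B''$ are joined by the increasing family of balls $(1-\theta)B'+\theta B''$. So if their radii have ratio $n+1$, then $|f_{B'}-f_{B''}|\le Cn\log n$.

Let $\xi_0,\xi_1,\dots$ now denote independent random points uniformly distributed in $K$, and let $\F_k$ be generated by $\xi_0,\dots,\xi_{k-1}$. Put $r_k=(1-1/n)^{-1}(n+1)^{-k}$, so that $\sum_{j>k}r_j=r_k/n$, and define
\[
X=\sum_{j\ge0}r_j\xi_j,\qquad B_k=\sum_{j<k}r_j\xi_j+\Big(1+\frac1n\Big)r_kK,\qquad M_k=\E[f(X)\,|\,\F_k].
\]
Then $X\in B_{k+1}\subset B_k$. Given $\F_k$, the density of $X$ is at most $1/|r_kK|\le e/|B_k|$. Consequently
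\[
|M_k-f_{B_k}|\le e,\qquad\E\big[|f(X)-M_k|\,\big|\,\F_k\big]\le2e,\qquad|M_{k+1}-M_k|\le D,
\]
where $D$ is a large absolute multiple of $n\log n$.

Stop each time that $M$ has moved by more than $D$ since the previous stop. The displacement between consecutive stops is at most $2D$, and each further stop occurs with conditional probability at most $2e/D$. Since $M_k\to f(X)$ almost surely,
\[
\PP(|f(X)-M_0|>2Dk)\le(2e/D)^k,\qquad k\ge1 .
\]
On $K=(1-1/n)r_0K$, the density of $X$ equals $1/|r_0K|\ge1/(4|K|)$. It follows that $|f_K-M_0|\le8e$ and
\[
\mu_K(\{|f-f_K|>3Dk\})\le4(2e/D)^k\le D^{-k/2}.
\]
For $t\ge T:=6D$ take $k=\lfloor t/(3D)\rfloor\ge t/T$. Since $D^2\ge T$, the hypothesis of Lemma \ref{LemExp} holds. Therefore $J(K)\le8T/\log T\le Cn$.

\subsection{The polydisc}

We may assume that $d$ is large. Let $k=\lceil\log_2d\rceil$, $m=d-k$ and $\delta=m^{-1/3}$. The first $k$ coordinates will carry a cutoff, and the last $m$ a bump. The bump detects that a disc cannot be covered evenly, up to its boundary, by smaller discs contained in it.

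For $t\in\mathbb R$, let
\[
N_t(z)=\#\{i>k:\ |z_i|>t\}.
\]
On a ball $B$, which is a product of discs of equal radius, $N_t$ is a sum of independent Bernoulli variables. If $\nu_t$ is its mean, then its variance is at most $\nu_t$, and so
\begin{equation}\label{sqrtN}
\int\big|\sqrt{N_t}-\sqrt{\nu_t}\big|\,d\mu_B\le1 .
\end{equation}

Consider a disc $\Delta\subset\mathbb C$ with center $y$ and radius $r\le1/2$. Let $p(t)$ be the proportion of $\Delta$ lying in $\{|z|>t\}$. We claim that
\begin{equation}\label{cap}
p(t)\approx\min\{1,h_+/r\}^{3/2},\qquad h=|y|+r-t,\quad \tfrac34\le t\le1 .
\end{equation}
We may assume that $h>0$ and, after a rotation, that $y>1/4$ is real. The set $\Delta\cap\{|z|>t\}$ contains the cap $\Delta\cap\{\operatorname{Re}z>t\}$ of depth $\min\{h,2r\}$. Conversely, if $y+\zeta$ belongs to this set, then $t^2<(y+r)^2-2y(r-\operatorname{Re}\zeta)$. Hence $r-\operatorname{Re}\zeta<h(y+r+t)/(2y)\le4h$, and the set lies in a cap of depth $4h$. This proves \eqref{cap}.

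Suppose that $\delta\le r\le1/2$, and choose $j$ with $2^{j-1}\delta<3r\le2^j\delta$. By \eqref{cap}, $p(1-\delta)\le C(p(1)+2^{-3j/2})$. If $p(1-\delta)>0$, then $\Delta\subset\{|z|>1-3r\}$, so $p(1-2^j\delta)=1$. Thus in all cases
\[
p(1-\delta)\le A^2\big(p(1)+2^{-3j/2}p(1-2^j\delta)\big),
\]
with $A$ absolute. Summing over the coordinates and taking square roots, we obtain for every ball of radius $r$
\begin{equation}\label{deficit}
\sqrt{\nu_{1-\delta}}\le A\sqrt{\nu_1}+A\,2^{-3j/4}\sqrt{\nu_{1-2^j\delta}} .
\end{equation}

Fix an absolute integer $j_0\ge1$ with $\sqrt2A\sum_{j\ge j_0}2^{-j/4}\le1/2$, and define
\[
G=\sqrt{N_{1-\delta}}-A\sqrt{N_1}-A\sum_{j\ge j_0}2^{-3j/4}\sqrt{N_{1-2^j\delta}} .
\]
Given a ball $B$ of radius $r$, let $G(B)$ be the same expression with $\nu_t$ in place of $N_t$. By \eqref{sqrtN} and \eqref{deficit},
\[
\int|G-G(B)|\,d\mu_B\le C,\qquad\text{and}\qquad G(B)\le0\quad\text{if }2^{j_0}\delta\le r\le1/2 .
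\]
For $B=K$ we have $\nu_1=0$, $\nu_{1-\delta}\ge m\delta$, and $\nu_{1-u}\le2mu$ for all $u>0$. Hence $G(K)\ge\frac12\sqrt{m\delta}=2\lambda$, where $\lambda=\frac14m^{1/3}$. By Chebyshev's inequality, $G\ge\lambda$ on at least half of $K$.

Finally, put
\[
\varphi(z)=\min\Big\{1,\big(2-8\max_{i\le k}|z_i|\big)_+\Big\},\qquad f=\varphi\cdot\min\{\lambda,G_+\}.
\]
Let $B$ have center $x$ and radius $r$.
\begin{enumerate}
\item[(a)] If $r\ge1/2$, then $\varphi_B\le4^{-k}$, and so $f_B\le\lambda4^{-k}\le1$.
\item[(b)] If $2^{j_0}\delta\le r<1/2$, then $f_B\le\int G_+\,d\mu_B\le C$.
\item[(c)] If $r<2^{j_0}\delta$, then $\lambda|\varphi-\varphi(x)|\le8r\lambda\le C$ on $B$. So $f$ differs from the constant $\varphi(x)\min\{\lambda,G(B)_+\}$ by at most $C$ in $L^1(\mu_B)$.
\end{enumerate}
Hence $\|f\|_{\BMO}\le C$ and $f_K\le1$. Since $\varphi$ and $G$ depend on different coordinates,
\[
\mu_K(\{f=\lambda\})\ge\tfrac12\,64^{-k}\ge\tfrac12\,n^{-6}.
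\]
It follows that $\|f-f_K\|_{\exp L(K)}\ge(\lambda-1)/\log(4n^6)$, and therefore $J(K)\ge c\,n^{1/3}/\log n$. \qed

\end{document}
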